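\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\F{\mathbb F_p}
\def\E{\mathbb E}
\def\K{\mathcal K}
\def\T{\mathcal T}
\numberwithin{equation}{section}
\begin{document}
\title{Arithmetic progressions in unbalanced product sets of prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{center}{\bf Abstract}\end{center}

{\it Fix $r\ge 3$ and $\varepsilon>0$. We show that the product set of $A,B\subset\F^*$ contains a non-trivial $r$-term progression whenever $|A|\ge p^{\varepsilon}$ and $|B|\ge p^{1-\kappa}$, with $\kappa=\kappa(r,\varepsilon)>0$ and $p$ large. This follows from a power saving for every Gowers norm of an average of $p^{\varepsilon}$ dilates of a bounded function of mean zero. For functions invariant under a multiplicative subgroup $G$, of any size, the saving is a power of $|G|$.}

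\bigskip

\noindent{\bf\large Introduction.}

Let $p$ be a prime, and for $A,B\subset\F^*$ write $AB=\{ab: a\in A,\ b\in B\}$. We are concerned with the question whether $AB$ must contain long progressions when one factor is very small and the other is sparse by a power of $p$. Our first theorem says that it must.

\medskip

\noindent{\bf Theorem 1.} {\it For every $r\ge3$ and $\varepsilon>0$ there exists $\kappa=\kappa(r,\varepsilon)>0$ with this property. Let $\delta>0$, let $p>p_0(r,\varepsilon,\delta)$, and let $A,B\subset\F^*$ satisfy
$$|A|\ge p^{\varepsilon},\qquad |B|\ge p^{1-\kappa}.$$
If $\Gamma\subset A\times B$ and $|\Gamma|\ge\delta|A||B|$, then $\{ab:(a,b)\in\Gamma\}$ contains a non-trivial $r$-progression.}

\medskip

Shparlinski \cite{S} proved that $AB$ contains an $r$-progression if
\be\label{shp}|A||B|\ge 2p^{2-\frac1{r-1}}.\ee
Chang \cite{C} proved Szemer\'edi's theorem for dense subsets of a multiplicative subgroup $G$ with $|G|>p^{1-\frac1{r2^{r+1}}}$, which corresponds to $A=B=G$. Both arguments rest on Weil's bound, and they need both factors to have size at least $p^{1-O(1/r)}$. For $r=3$ a small factor can be handled by Fourier analysis. For $r\ge4$ we know of no earlier result that allows $\varepsilon$ to be small. Note that $AB$ may have density $p^{-\kappa}$, so by Behrend's example \cite{Be} no bound in Szemer\'edi's theorem can imply Theorem 1.

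The main work is the following estimate for Gowers norms.

\medskip

\noindent{\bf Theorem 2.} {\it For every $k\ge2$ and $\varepsilon>0$ there exists $\tau=\tau(k,\varepsilon)>0$ such that for large $p$
\be\label{main}\Big\|\frac1{|A|}\sum_{m\in A}\alpha(m)f(mx)\Big\|_{U^k}\le p^{-\tau}.\ee
Here $A\subset\F^*$ is any set with $|A|\ge p^{\varepsilon}$, the weights satisfy $|\alpha|\le1$, and $f:\F\to\mathbb C$ is any function with $|f|\le1$ and $\E f=0$.}

\medskip

For $k=2$ this is a form of the classical bound for bilinear exponential sums. When the dilations form a group we get an estimate in which $p$ does not appear.

\medskip

\noindent{\bf Theorem 3.} {\it There is an absolute constant $c>0$ such that for every prime $p$, every subgroup $G<\F^*$ and every $G$-invariant $f:\F\to\mathbb C$ with $|f|\le1$,
\be\label{sub}\|f-\E f\|_{U^k}\le 5k\,|G|^{-c^k}\qquad(k\ge2).\ee
Consequently, for each $r\ge3$ there is $\kappa(r)>0$ such that, if $Q$ is a union of cosets of $G$ with $|Q|\ge p|G|^{-\kappa(r)}$ and $|G|>C(r,\delta)$, then every subset of $Q$ of size at least $\delta|Q|$ contains a non-trivial $r$-progression.}

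\medskip

The exponent in \eqref{sub} has to decay exponentially in $k$. Also, \eqref{main} and \eqref{sub} are false over $\mathbb F_{p^2}$ as soon as $k\ge3$. (See Remarks 3.1 and 3.2.)

\smallskip

These results may be viewed as higher order versions of the asymmetric sum-product estimates of Bourgain \cite{Bo} and Shkredov \cite{Sh}, which concern sumsets and additive energies. Over the integers, Frantzikinakis and Host \cite{FH} derived qualitative Gowers uniformity from multiplicativity by means of nilsequences. The bounds in the inverse theorem behind that approach are quasipolynomial \cite{LSS}, which is not enough for a power saving.

Our proof uses neither Weil's bound nor the inverse theorem. As in Peluse's degree lowering \cite{P}, we descend one order at a time. The induction runs over a class of correlation functions in several variables which is closed under products and under separate dilations of the variables. The inductive step starts from Gowers' argument for the $U^3$ norm \cite{G}. This gives an approximately linear map, and we show that every way in which the map can fail to be linear is recorded by a correlation in one variable fewer.

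\smallskip

The value of $\kappa$ that we obtain is very small, and we do not determine the best one. It does have to tend to zero as $r$ grows.

\medskip

\noindent{\bf Proposition 4.} {\it Let $r\ge6$ and $0<\varepsilon<\frac13$. For all large $p$ there are $A,B\subset\F^*$ with
$$|A|\ge p^{\varepsilon},\qquad |B|\ge \tfrac1{100}\,p^{1-\frac4r}$$
such that $AB$ has no non-trivial $r$-progression.}

\medskip

\noindent{\bf\large Notations.}
A non-trivial $r$-progression is a sequence $x,x+y,\dots,x+(r-1)y$ with $y\ne0$. We put $e(x)=\exp(2\pi ix/p)$. The symbol $\E$ stands for an average, with each variable ranging over $\F$ unless stated otherwise. Inner products, $L^2$ norms and the Fourier coefficients $\hat f(\xi)=\E_xf(x)e(-\xi x)$ are normalized. With $\Delta_hf(x)=f(x+h)\overline{f(x)}$, the Gowers norms are given by
$$\|f\|_{U^k}^{2^k}=\E_{x,h_1,\dots,h_k}\Delta_{h_1}\cdots\Delta_{h_k}f(x).$$
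They are seminorms, they increase with $k$, and $\|f\|_{U^1}=|\E f|$. (See \cite{TV}, Chapter 11.) We write $jY$ for the $j$-fold sumset of $Y$. The letter $C$ on its own denotes an absolute constant, not always the same one.

\section{Box correlations and their spectra.}

The aim of this section is Lemma 1.2, which is the inductive step for Theorems 2 and 3.

Let ${\bf e}_1,\dots,{\bf e}_n$ be the standard basis of $\F^n$. For $b:\F^n\to\mathbb C$ with $|b|\le1$, put
$$\Phi_b(h_1,\dots,h_n)=\E_{x\in\F^n}\Delta_{h_1{\bf e}_1}\cdots\Delta_{h_n{\bf e}_n}b(x).$$
Let $\K_n$ be the convex hull of all such functions.

\medskip

\noindent{\bf Lemma 1.1.} {\it The class $\K_n$ is closed under complex conjugation, under products, under permutations of the variables, and under multiplication of one variable by a non-zero constant. For $n\ge2$, fixing one variable maps $\K_n$ into $\K_{n-1}$. The Fourier coefficients of a function in $\K_1$ are non-negative and have sum at most $1$.}

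\smallskip

\noindent{\bf Proof.} It is enough to consider the functions $\Phi_b$. We have $\overline{\Phi_b}=\Phi_{\bar b}$ and
$$\Phi_b\Phi_{b'}=\E_{z\in\F^n}\Phi_{b(\cdot)b'(\cdot+z)}.$$
Permuting or dilating the variables of $\Phi_b$ amounts to a change of variables of the same kind in $b$. Next, $\Phi_b(a,\cdot)$ is the average over $x_1$ of $\Phi_{b'}$, where $b'=b(x_1+a,\cdot)\overline{b(x_1,\cdot)}$. Finally, for $n=1$ we have $\hat\Phi_b=|\hat b|^2$. $\quad\square$

\medskip

For $\Phi\in\K_n$ and $h\in\F^{n-1}$, we take the Fourier transform in the last variable and set
$$W_\Phi(h,\xi)=\E_y\Phi(h,y)e(-\xi y),\qquad R(\Phi)=\E_{h}\max_{\xi\ne0}W_\Phi(h,\xi).$$
By Lemma 1.1,
\be\label{mass}W_\Phi\ge0\quad\text{and}\quad\sum_\xi W_\Phi(h,\xi)\le1\ \text{ for every }h.\ee

For $n\ge2$ we define four operations on the last two variables. With $h\in\F^{n-2}$, let
\be\label{ops}\begin{aligned}
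\T_1\Phi(h,y)&=\E_a\Phi(h,a,y),\\
\T_2\Phi(h,y)&=\E_{a\ne0}\Phi(h,a,y/a),\\
\T_3\Phi(h,y)&=\E_{a_1+\dots+a_8=0}\ \Phi(h,a_1,y)\cdots\Phi(h,a_8,y),\\
\T_4\Phi(h,a)&=\E_y|\Phi(h,a,y)|^2.
\end{aligned}\ee
By Lemma 1.1, each $\T_i$ maps $\K_n$ into $\K_{n-1}$.

\medskip

\noindent{\bf Lemma 1.2.} {\it There is an absolute constant $0<c_0\le\frac12$ such that for all $n\ge2$ and $\Phi\in\K_n$,
$$R(\Phi)\le2\Big(\frac1p+\sum_{i=1}^4R(\T_i\Phi)\Big)^{c_0}.$$}

We need two known results. The first is the Balog--Szemer\'edi--Gowers theorem combined with the Pl\"unnecke--Ruzsa inequality. (See \cite{TV}, Chapters 2 and 6.) The second is the linearity test of Blum, Luby and Rubinfeld \cite{BLR}.

\medskip

\noindent{\bf Theorem BSG.} {\it Let $X$ be a finite non-empty set in an abelian group, and let $0<\theta\le\frac12$. Suppose that $x_1-x_2=x_3-x_4$ has at least $\theta|X|^3$ solutions in $X$. Then some $Y\subset X$ satisfies $|Y|\ge\theta^C|X|$ and $|5Y-4Y|\le\theta^{-C}|Y|$.}

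\medskip

\noindent{\bf Theorem BLR.} {\it Suppose $\psi:\F\to\F$ satisfies $\psi(a+a')=\psi(a)+\psi(a')$ for all but at most $p^2/100$ pairs $(a,a')$. Then there is $\lambda\in\F$ such that $\psi(a)=\lambda a$ for all but at most $p/50$ values of $a$.}

\medskip

\noindent{\bf Proof of Lemma 1.2.} It suffices to treat $n=2$. The general case then follows by fixing $h$ in \eqref{ops}, averaging over $h$, and using the concavity of $t^{c_0}$.

Write $P(a,\xi)=W_\Phi(a,\xi)$ and $W_i=W_{\T_i\Phi}$. Since $\Phi(a,y)=\sum_\xi P(a,\xi)e(\xi y)$, we have
\be\label{Ws}
W_1(\xi)=\E_aP(a,\xi),\quad W_2(\xi)=\E_{a\ne0}P(a,\xi a),\quad W_3(\xi)=p^{-7}P^{*8}(0,\xi),
\ee
where $*$ is convolution on $\F^2$ with respect to counting measure. For a function $F$ on $\F^2$, put
$$\tilde F(u,y)=\E_a\sum_\xi F(a,\xi)e(\xi y-ua),$$
so that
\be\label{inv}F(a,\xi)=\sum_u\E_y\tilde F(u,y)e(ua-\xi y).\ee
Then $\tilde P(u,y)=\E_a\Phi(a,y)e(-ua)$, which is non-negative by Lemma 1.1. Thus $P$ is positive definite on $\F^2$. Being real, it is also even. By \eqref{mass}, we have $0\le P\le1$ and $\sum_zP(z)\le p$.

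Put
$$\delta=R(\Phi),\qquad\sigma=\frac1p+\sum_{i=1}^4R(\T_i\Phi).$$
We may assume that $\delta>0$.

\smallskip

\noindent(1). {\it A graph with small sumsets.}

For at least $\delta p/2$ values of $a$ there is $\xi\ne0$ with $P(a,\xi)\ge\delta/2$. Choose one $\xi$ for each such $a$, and let $X\subset\F^2$ be the resulting graph. Let $d(z)$ be the number of ways to write $z$ as a difference of two elements of $X$. Since $P$ is positive definite and $P(0,0)\le1$, two applications of the Cauchy--Schwarz inequality give
$$\Big(\frac\delta2|X|\Big)^2\le\Big(\sum_{z\in X}P(z)\Big)^2\le\sum_{z,z'\in X}P(z-z')\le\Big(p\sum_zd(z)^2\Big)^{1/2}.$$
Hence $\sum_z d(z)^2\ge(\delta/2)^5|X|^3$. By Theorem BSG there is $Y\subset X$ with
\be\label{Y}|Y|\ge p/L,\qquad|5Y-4Y|\le L|Y|,\qquad P\ge1/L\ \text{ on }Y,\ee
where $L=(2/\delta)^C$. We take $C\ge10$, so that $L>1000$.

The lemma follows once we show that $\sigma>L^{-60}$. Assume from now on that $\sigma\le L^{-60}$.

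\smallskip

\noindent(2). {\it Extending the graph over almost all of $\F$.}

Let
$$N(z)=\E_{w\in Y}P(z-w),\qquad v(a)=\sum_\xi N(a,\xi)^2.$$
By \eqref{Y}, the sum of $N$ over $2Y$ is at least $|Y|/L$. Therefore
$$\E v\ge\frac{(|Y|/L)^2}{p\,|2Y|}\ge L^{-4}.$$
By \eqref{inv} and Parseval's identity, $v(a)=\E_y\big|\sum_u\tilde N(u,y)e(ua)\big|^2$, and so
$$\hat v(\eta)=\E_y\sum_u\tilde N(u+\eta,y)\overline{\tilde N(u,y)}.$$
The same expression with $\tilde P$ in place of $\tilde N$ equals $W_4(\eta)$. Since $N$ is an average of translates of $P$, we have $|\tilde N|\le\tilde P$, and hence $|\hat v|\le W_4$. The variance of $v$ is thus at most
$$\sum_{\eta\ne0}W_4(\eta)^2\le R(\T_4\Phi)\le\sigma.$$
By Chebyshev's inequality, $v\ge L^{-5}$ on a set $S\subset\F$ with $|S|\ge(1-1/L)p$. As $\sum_\xi N(a,\xi)\le1$, we can choose $\phi:\F\to\F$ such that $N\ge L^{-5}$ on
$$Z=\{(a,\phi(a)):a\in S\}.$$

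Take a maximal set $Z_0\subset Z$ for which the sets $z-Y$, $z\in Z_0$, are disjoint. The sum of $P$ over each of them is $|Y|N(z)\ge pL^{-6}$. Hence
\be\label{cover}|Z_0|\le L^6,\qquad Z\subset Z_0+Y-Y.\ee

\smallskip

\noindent(3). {\it The extended graph is close to a line.}

Let $\Omega=\{\eta:(0,\eta)\in2Z-2Z\}$. Because $Y$ is a graph, the set $(\{0\}\times\Omega)+Y$ has $|\Omega||Y|$ elements. By \eqref{cover} it lies in $2Z_0-2Z_0+5Y-4Y$. So $|\Omega|\le L^{25}$.

By \eqref{Y} we have
$$1_Z\le L^5N\le L^7p^{-1}\,P*P.$$
Using \eqref{Ws} and the evenness of $P$, we see that the equation
$$z_1+z_2-z_3-z_4=(0,\eta)$$
has at most $L^{28}p^3W_3(\eta)$ solutions in $Z$. The total over all non-zero $\eta\in\Omega$ is at most $L^{53}\sigma p^3\le p^3/L$. Allowing also for arguments outside $S$, we find that
$$\phi(a_0+a+a')+\phi(a_0)=\phi(a_0+a)+\phi(a_0+a')$$
fails for at most $5p^3/L<p^3/100$ triples $(a_0,a,a')$. For a suitable $a_0$, Theorem BLR therefore applies to $\psi(a)=\phi(a_0+a)-\phi(a_0)$. It follows that at least $p/2$ points of $Z$ lie on one line, of slope $\lambda\in\F$ say.

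\smallskip

\noindent(4). {\it The contradiction.}

Suppose that $Y$ meets exactly $t$ lines of slope $\lambda$. Then
$$tp/2\le|Z+Y|\le|Z_0|\,|2Y-Y|\le L^7|Y|.$$
So one of these lines, say $\xi=\lambda a+\beta$, contains at least $|Y|/t\ge pL^{-8}$ points of $Y$. This gives
\be\label{line}\E_aP(a,\lambda a+\beta)\ge L^{-9}.\ee
The points of $Y$ have $\xi\ne0$, so $(\lambda,\beta)\ne(0,0)$. If $\lambda=0$, the left side of \eqref{line} is $W_1(\beta)\le\sigma$. If $\lambda\ne0$, then by \eqref{inv} the left side is
$$\E_y\tilde P(\lambda y,y)e(-\beta y)\le\E_y\tilde P(\lambda y,y)=\E_aP(a,\lambda a)\le W_2(\lambda)+\frac1p\le\sigma.$$
In both cases $\sigma\ge L^{-9}$, contrary to our assumption. $\quad\square$

\section{Averages of dilates of a correlation.}

We now iterate Lemma 1.2 to show that averaging a correlation over dilations makes it nearly constant.

Write $\Phi\preceq\Psi$ if $\Psi-\Phi$ lies in the convex cone $\mathbb R_{\ge0}\K_n$. For $m\in\F^*$ and a vector ${\bf w}=(w_1,\dots,w_n)$ of positive integers, let
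$$\Phi^{m,{\bf w}}(h_1,\dots,h_n)=\Phi(m^{w_1}h_1,\dots,m^{w_n}h_n).$$

\noindent{\bf Lemma 2.1.} {\it Let $\Phi,\Psi\in\K_n$, $K\ge1$ and $w_1+\dots+w_n\le s$. Let $H\subset\F^*$ be non-empty, and suppose that
\be\label{dom}\Phi^{m,{\bf w}}\preceq K\Psi\quad\text{for all }m\in H.\ee
Then
$$R(\Phi)\le20\bigg(\frac{sK^{8^{n-1}}}{|H|}\bigg)^{c_0^{n-1}}.$$}

\noindent{\bf Proof.} Let $n=1$ and $\xi\ne0$. By \eqref{dom} and Lemma 1.1, we have $W_\Phi(\xi)\le KW_\Psi(m^{w_1}\xi)$ for all $m\in H$. The elements $m^{w_1}\xi$ take at least $|H|/s$ values. Summing over these values and using \eqref{mass}, we get $W_\Phi(\xi)\le sK/|H|$.

Now let $n\ge2$. A change of the averaging variables in \eqref{ops} shows that
$$\T_i(\Phi^{m,{\bf w}})=(\T_i\Phi)^{m,{\bf w}_i},$$
where
$$\begin{aligned}{\bf w}_1={\bf w}_3&=(w_1,\dots,w_{n-2},w_n),\\
{\bf w}_2&=(w_1,\dots,w_{n-2},w_{n-1}+w_n),\\
{\bf w}_4&=(w_1,\dots,w_{n-2},w_{n-1}).\end{aligned}$$
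Each ${\bf w}_i$ has positive entries with sum at most $s$.

Write $K\Psi=\Phi^{m,{\bf w}}+\Theta$ with $\Theta\succeq0$, apply $\T_i$, and multiply out. One term is $\T_i(\Phi^{m,{\bf w}})$, and all the others are $\succeq0$ by Lemma 1.1. The operations are homogeneous of degrees $1,1,8,2$, so
$$(\T_i\Phi)^{m,{\bf w}_i}\preceq K^8\,\T_i\Psi\quad\text{for all }m\in H.$$

Put $\theta=sK^{8^{n-1}}/|H|$. Then $\theta\ge1/p$, and we may assume that $\theta\le1$. By induction $R(\T_i\Phi)\le20\,\theta^{c_0^{n-2}}$ for each $i$. Lemma 1.2 now gives
$$R(\Phi)\le2\big(81\,\theta^{c_0^{n-2}}\big)^{c_0}\le18\,\theta^{c_0^{n-1}}.\quad\square$$

\medskip

For the rest of the section, fix $n\ge1$ and $f:\F\to\mathbb C$ with $|f|\le1$. Let
\be\label{Phi}\Phi(h_1,\dots,h_n)=\E_x\Delta_{h_1}\cdots\Delta_{h_n}f(x).\ee
This is $\Phi_b$ for $b(x)=f(x_1+\dots+x_n)$. It is symmetric in its variables, and $\E\Phi=\|f\|_{U^n}^{2^n}$. We abbreviate $\Phi^m(h)=\Phi(mh)$ and $f^m(x)=f(mx)$. Expanding the norm gives
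\be\label{id}\E_y\big\|f^m(\cdot+y)\overline{f^{m'}}\big\|_{U^n}^{2^n}=\langle\Phi^m,\Phi^{m'}\rangle.\ee
The quantity to be bounded is the variance
$$V_n(A)=\big\|\E_{m\in A}\Phi^m-\E\Phi\big\|_2^2.$$
All our bounds for it are uniform in $f$.

\medskip

\noindent{\bf Lemma 2.2.} {\it If $H\subset\F^*$ is non-empty and $|HH|\le K|H|$, then
$$V_n(H)\le20n\bigg(\frac{nK^{8^{n-1}}}{|H|}\bigg)^{c_0^{n-1}}.$$}

\noindent{\bf Proof.} Put $\Theta=\E_{m\in H}\Phi^m$ and $\Psi=\E_{m\in HH}\Phi^m$. For $m\in H$ we have $mH\subset HH$, and hence $\Theta^m\preceq K\Psi$.

Now $V_n(H)$ is the sum of $|\hat\Theta|^2$ over the non-zero frequencies in $\F^n$. Each of these has a non-zero coordinate, and $\Theta$ is symmetric. By Parseval's identity and \eqref{mass},
$$V_n(H)\le n\,\E_h\sum_{\xi\ne0}W_\Theta(h,\xi)^2\le nR(\Theta).$$
It remains to apply Lemma 2.1 with ${\bf w}=(1,\dots,1)$. $\quad\square$

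\medskip

To pass to arbitrary sets we pigeonhole among level sets, in the manner of Bourgain, Glibichuk and Konyagin \cite{BGK}.

\medskip

\noindent{\bf Lemma 2.3.} {\it There is $\tau_1=\tau_1(n,\varepsilon)>0$ such that $V_n(A)\le p^{-\tau_1}$ for all large $p$ and all $A\subset\F^*$ with $|A|\ge p^\varepsilon$.}

\smallskip

\noindent{\bf Proof.} Let $\rho(m)=\langle\Phi^m-\E\Phi,\Phi-\E\Phi\rangle$. This is real by \eqref{id}, and $|\rho|\le1$. For any non-empty $H\subset\F^*$, the Cauchy--Schwarz inequality gives
\be\label{rho}\big(\E_{m\in H}\rho(m)\big)^2\le V_n(H)=\E_{m,m'\in H}\rho(m/m').\ee

Let $\eta>0$ be small in terms of $n$ and $\varepsilon$, and let $J=\lceil1/\eta\rceil$. For $0\le j\le J$ put
$$\gamma_j=p^{-3^{j-J}\eta},\qquad S_j=\{m\in\F^*:\rho(m)\ge\gamma_j\}.$$
The sets $S_j$ increase with $j$. Also $\gamma_j\ge p^{-\eta}$, and $\gamma_{j+1}=\gamma_j^3\le\gamma_j^2/2$ when $p$ is large.

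We claim that $|S_0|<p^{\varepsilon/2}$. Suppose not. Since $|S_J|<p$, there is $j<J$ with $|S_{j+1}|\le p^\eta|S_j|$. By \eqref{rho} with $H=S_j$, at least $\gamma_{j+1}|S_j|^2$ pairs $m,m'\in S_j$ have $m/m'\in S_{j+1}$. So the number of solutions of $m_1/m_2=m_3/m_4$ in $S_j$ is at least
$$\frac{\gamma_{j+1}^2|S_j|^4}{|S_{j+1}|}\ge p^{-3\eta}|S_j|^3.$$
Theorem BSG, applied in the group $\F^*$, gives $H\subset S_j$ with
$$|H|\ge p^{\frac\varepsilon2-C\eta},\qquad|HH|\le p^{C\eta}|H|.$$
By \eqref{rho} and Lemma 2.2,
$$p^{-2\eta}\le V_n(H)\le20n^2\,p^{-c_0^{n-1}(\frac\varepsilon2-8^nC\eta)}.$$
This is false for $\eta$ small and $p$ large, which proves the claim.

By the identity in \eqref{rho}, we conclude that
$$V_n(A)\le\gamma_0+\frac{|S_0|}{|A|}\le\gamma_0+p^{-\varepsilon/2}.\quad\square$$

\section{Gowers norms of multiplicative averages.}

Here we deduce the estimates \eqref{sub} and \eqref{main}.

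Given $A\subset\F^*$ and $|\alpha|\le1$, write $Tf=\E_{m\in A}\alpha(m)f^m$. Let $|f|\le1$ and $n\ge1$, and let $\Phi$ be as in \eqref{Phi}. By the triangle inequality, convexity and \eqref{id},
$$\|Tf\|_{U^{n+1}}^{2^{n+1}}=\E_y\|\Delta_yTf\|_{U^n}^{2^n}\le\E_{m,m'\in A}\langle\Phi^m,\Phi^{m'}\rangle=\|f\|_{U^n}^{2^{n+1}}+V_n(A).$$
Therefore
\be\label{step}\|Tf\|_{U^{n+1}}\le\|f\|_{U^n}+V_n(A)^{1/2^{n+1}}.\ee

\medskip

\noindent{\bf Proof of \eqref{sub}.} Let $f_0=(f-\E f)/2$, and take $A=G$ and $\alpha=1$. Then $Tf_0=f_0$. Lemma 2.2 with $K=1$ gives $V_n(G)\le20n^2|G|^{-c_0^{n-1}}$. Put $c=c_0/2$. Since $(20n^2)^{1/2^{n+1}}<\frac52$, it follows from \eqref{step} that
$$\|f_0\|_{U^{n+1}}\le\|f_0\|_{U^n}+\tfrac52|G|^{-c^k}\qquad(1\le n<k).$$
We add these inequalities and use $\|f_0\|_{U^1}=0$. $\quad\square$

\medskip

\noindent{\bf Proof of Theorem 2.} The adjoint $T^*$ is an operator of the same kind as $T$, with $A^{-1}$ in place of $A$. Both preserve the class of functions that are bounded by $1$ and have mean zero. Let $F$ be in this class. We apply \eqref{step} and Lemma 2.3 to the leftmost $k-1$ factors of $(TT^*)^k$, one after another. This brings us down to a $U^1$ norm, which vanishes. Hence
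\be\label{iter}\|(TT^*)^kF\|_{U^k}\le p^{-\tau_2}\ee
for large $p$, where $\tau_2=\tau_2(k,\varepsilon)>0$.

We return to a single $T$ by duality. Let $g=Tf$. Separating one vertex of the cube in the definition of the norm, we write
$$\|g\|_{U^k}^{2^k}=\langle g,D\rangle,$$
where $D$ is the dual function of $g$. Then $|D|\le1$. By the Gowers--Cauchy--Schwarz inequality, $|\langle u,D\rangle|\le\|u\|_{U^k}$ for every function $u$.

Take $F=(D-\E D)/2$. Since $\E g=0$,
$$\|g\|_{U^k}^{2^k}=2\langle Tf,F\rangle\le2\|T^*F\|_2.$$
The operator $TT^*$ is positive semidefinite, and $\|F\|_2\le1$. By the spectral theorem, H\"older's inequality and \eqref{iter},
$$\|T^*F\|_2^{2k}=\langle TT^*F,F\rangle^k\le\langle(TT^*)^kF,F\rangle=\tfrac12\langle(TT^*)^kF,D\rangle\le p^{-\tau_2}.$$
Thus $\|g\|_{U^k}^{2^k}\le2p^{-\tau_2/2k}$, and \eqref{main} follows. $\quad\square$

\medskip

\noindent{\bf Remark 3.1.} Let $G$ be the group of squares, and let $f$ be the Legendre symbol, redefined so that $f(0)=1$. Then $\E f=1/p$. The term $y=0$ in $\E_y\|\Delta_yf\|_{U^{k-1}}^{2^{k-1}}$ shows that $\|f\|_{U^k}\ge p^{-1/2^k}$. So $c^k$ in \eqref{sub} cannot be replaced by anything larger than $2^{-k}$.

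\medskip

\noindent{\bf Remark 3.2.} On $\mathbb F_{p^2}$ the function $e(x^{p+1})$ is invariant under the subgroup of order $p+1$ and has mean $-1/p$. It is a quadratic phase, so its $U^3$ norm is $1$. Primality enters our proof through Theorem BLR, since every additive map of $\F$ is multiplication by a scalar.

\section{Progressions in product sets and in unions of cosets.}

This section contains the proofs of Theorem 1 and of the second part of Theorem 3. As in \cite{C}, we verify a linear forms condition and then apply the relative Szemer\'edi theorem of Green and Tao \cite{GT}. We use the version due to Conlon, Fox and Zhao. (See Theorem 2.4 in \cite{CFZ}.)

\medskip

\noindent{\bf Theorem CFZ.} {\it Let $r\ge3$ and $\delta>0$. Consider the $r2^{r-1}$ linear forms
\be\label{forms}\sum_{i\ne j}(i-j)x_i^{(\omega_i)},\qquad1\le j\le r,\quad\omega\in\{0,1\}^{\{1,\dots,r\}\setminus\{j\}},\ee
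in the variables $x_i^{(0)},x_i^{(1)}\in\F$, $1\le i\le r$. Let $\nu=\nu^{(p)}\ge0$ be functions on $\F$ such that $\E\prod_{\psi\in\mathcal S}\nu(\psi(x))=1+o(1)$ as $p\to\infty$, for every subfamily $\mathcal S$ of \eqref{forms}. If $p$ is large, $0\le F\le\nu$ and $\E F\ge\delta$, then
\be\label{count}\E_{x,y}F(x)F(x+y)\cdots F(x+(r-1)y)\ge c(r,\delta)>0.\ee}

The condition on $\nu$ is checked with the following standard lemma.

\medskip

\noindent{\bf Lemma 4.1.} {\it Let $\psi_1,\dots,\psi_t$ be non-zero, pairwise non-proportional linear forms on $\F^d$. If $M\ge1$ and $0\le\nu_i\le M$ for all $i$, then
$$\Big|\E_x\prod_{i=1}^t\nu_i(\psi_i(x))-1\Big|\le tM^{t-1}\max_i\|\nu_i-1\|_{U^t}.$$}

\noindent{\bf Proof.} By telescoping, it is enough to show that $|\E\prod_if_i(\psi_i(x))|\le\|f_1\|_{U^t}$ whenever $|f_i|\le1$ for $i\ge2$. This is clear for $t=1$. Otherwise, for each $i\ge2$ choose a vector $v_i$ with $\psi_i(v_i)=0$ and $\psi_1(v_i)=1$. Replace $x$ by $x+\sum_{i\ge2}y_iv_i$ and average over the $y_i$. The $i$-th factor does not depend on $y_i$. Applying the Cauchy--Schwarz inequality in $y_2,\dots,y_t$ gives the bound $\|f_1\|_{U^{t-1}}\le\|f_1\|_{U^t}$. $\quad\square$

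\medskip

For $p>r$, different forms in \eqref{forms} involve different sets of variables. So Lemma 4.1 applies to every subfamily. In the next two proofs $t=r2^{r-1}$.

\medskip

\noindent{\bf Proof of Theorem 1.} Take $\tau=\tau(t,\varepsilon)\le1$ from Theorem 2, and let $\kappa=\tau/2t$. Put $M=p/|B|\le p^\kappa$ and
$$\nu(x)=M\,\E_{a\in A}1_B(x/a).$$
Then $0\le\nu\le M$. Theorem 2, applied to the set $A^{-1}$ and the function $1_B-1/M$, gives $\|\nu-1\|_{U^t}\le Mp^{-\tau}$. By Lemma 4.1, the hypothesis of Theorem CFZ holds with error at most $tM^tp^{-\tau}\le tp^{-\tau/2}$.

The function
$$F(x)=\frac M{|A|}\,\big|\{(a,b)\in\Gamma:ab=x\}\big|$$
satisfies $0\le F\le\nu$ and $\E F\ge\delta$, so \eqref{count} holds. The terms with $y=0$ contribute at most $M^r/p=o(1)$. Hence the support of $F$ contains a non-trivial $r$-progression. $\quad\square$

\medskip

\noindent{\bf End of the proof of Theorem 3.} Let $\kappa(r)=c^t/2t$. Put $M=p/|Q|\le|G|^{\kappa(r)}$ and $\nu=M1_Q$. By \eqref{sub} and Lemma 4.1, the hypothesis of Theorem CFZ holds with error at most $5t^2|G|^{-c^t/2}$. This tends to zero as $|G|\to\infty$, and so does $M^r/p$. We conclude as before, taking $F$ to be $M$ times the indicator function of the given subset. $\quad\square$

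\medskip

\noindent{\bf Remark 4.1.} The same argument counts solutions of general systems. Let $\psi_1,\dots,\psi_t$ be any forms as in Lemma 4.1, and let $\tau=\tau(t,\varepsilon)$. Suppose that $A_i,B_i\subset\F^*$ satisfy $|A_i|\ge p^\varepsilon$ and $|B_i|\ge p^{1-\tau/2t}$. Then the system
$$a_ib_i=\psi_i(x),\qquad a_i\in A_i,\ b_i\in B_i\quad(1\le i\le t),\qquad x\in\F^d,$$
has $\big(1+O(tp^{-\tau/2})\big)\,p^{d-t}\prod_i|A_i||B_i|$ solutions for large $p$.

\medskip

\noindent{\bf Remark 4.2.} Let $A,B$ be as in Theorem 1, and suppose that $|AB|\le K|B|$ with $K$ fixed. Then for large $p$ the set $B$ itself contains a non-trivial $r$-progression. To see this, apply the theorem to $\Gamma=\{(a^{-1},ab):a\in A,\ b\in B\}\subset A^{-1}\times AB$.

\section{Construction of product sets with no $r$-progressions.}

It remains to establish Proposition 4.

Let $n=\lceil p^\varepsilon\rceil$. Consider the equations
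\be\label{tri}ug^{i_1}+vg^{i_2}=(u+v)g^{i_3}\ee
in an unknown $g\in\F^*$, where $1\le u,v\le r$ and $i_1,i_2,i_3\in[0,2n)$ are distinct integers. After dividing by the lowest power of $g$, there are $O(r^2n^2)$ such equations, and each has fewer than $2n$ roots. There are $p^{1-o(1)}$ primitive roots and $\varepsilon<\frac13$. So some primitive root $g$ satisfies none of the equations \eqref{tri}.

Let $J=\lfloor(p-1)/n\rfloor$, and put
$$A=\{g^i:0\le i<n\},\qquad Q_j=\{g^{nj+i}:0\le i<2n\}\quad(0\le j<J).$$
Each element of $\F$ lies in at most two of the sets $Q_j$. By the choice of $g$, each $Q_j$ contains at most two terms of any non-trivial $r$-progression.

Choose $I\subset\{0,\dots,J-1\}$ at random, including each index independently with probability $\theta=p^{-4/r}/32$. Let $B=\bigcup_{j\in I}g^{nj}A$. Then
$$|B|=n|I|,\qquad AB\subset\bigcup_{j\in I}Q_j.$$
A given non-trivial $r$-progression meets at most $2r$ of the sets $Q_j$. If it lies in $AB$, then at least $r/2$ of the corresponding indices belong to $I$. So the probability that $AB$ contains such a progression is at most
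$$p^2\,4^r\,\theta^{r/2}=2^{-r/2}\le\tfrac18.$$
On the other hand $\theta J\to\infty$, because $\frac4r+\varepsilon<1$. Hence $|I|\ge\theta J/2$ with probability $1-o(1)$, and in that case $|B|\ge p^{1-4/r}/100$ for large $p$. Some choice of $I$ therefore has both required properties. $\quad\square$

\end{document}
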